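# Random graph colouring beyond condensation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $k$-colourability threshold of $G(n,d/n)$ lies at $d=(2k-1)\ln k-1+O(\ln k/k)$. For large $k$ the best previous lower bound was the condensation threshold $d_c=(2k-1)\ln k-2\ln2+o_k(1)$. Between these two thresholds we determine the exponential growth rate of the number of colourings, to leading order in $k$. For every fixed large $k$ we also prove that the phase transition at $d_c$ is of second order.

## 1. Introduction

Let $Z$ be the number of proper $k$-colourings of $G(n,d/n)$, and put
$$\varphi(d)=\ln k+\tfrac d2\ln(1-1/k).$$

### Previous results

Bapst, Coja-Oghlan, Hetterich, Raßmann and Vilenchik [7] located the condensation threshold $d_c=(2k-1)\ln k-2\ln 2+o_k(1)$ exactly for large $k$. Their main theorem says that $\mathbb E Z^{1/n}\to e^{\varphi(d)}$ for $d<d_c$, whereas $\limsup\mathbb E Z^{1/n}<e^{\varphi(d)}$ for $d>d_c$. Coja-Oghlan, Krzakala, Perkins and Zdeborová [9] gave a variational formula for the condensation threshold for all $k\ge3$. Neither result shows that any colouring exists above $d_c$.

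For large $k$, the best bounds on colourability that I know of are
$$
\begin{aligned}
Z>0\ \text{ w.h.p.}&\quad\text{if } d<d_c,\\
Z=0\ \text{ w.h.p.}&\quad\text{if } d>(2k-1)\ln k-1+o_k(1).
\end{aligned}\tag{1}
$$
The first is due to Coja-Oghlan and Vilenchik [11], who improved on Achlioptas and Naor [3]; its exact form is from [7]. The second is due to Coja-Oghlan [8], and was rederived by interpolation by Ayre, Coja-Oghlan and Greenhill [6]. Physicists predict that the second bound is tight and that a condensed phase fills the gap [13, 17].

Recently Panchenko [14] proved the Mézard–Parisi variational formula for the Potts antiferromagnet at positive temperature. It is an infimum over hierarchies of arbitrary depth, and it does not produce proper colourings. For a different model, regular NAE-SAT, the condensed phase was analysed in [15].

### New results

For $c\ge1$ define
$$\Psi(c)=\inf_{0<y<1}\frac{c/2-1+2^{y-1}}{y}.$$
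This function is continuous and strictly increasing. Calculus gives $\Psi(c)=c/2$ for $c\ge2\ln2$. For $1\le c\le2\ln 2$ it gives
$$\Psi(c)=a\ln2,\qquad\text{where } a=a(c)\in[\tfrac12,1]\text{ solves } a\ln(2a)-a+1=c/2. \tag{2}$$

**Theorem 1.** There are absolute constants $k_0,C$ such that the following holds for $k\ge k_0$. Let $\varepsilon=C\ln k/k$ and write $d=(2k-1)\ln k-c$.

(a) If $c\ge1+\varepsilon$, then $G(n,d/n)$ is $k$-colourable w.h.p. If $c\le1-\varepsilon$, then w.h.p. it is not.

(b) If $1+\varepsilon\le c\le2$, then w.h.p.
$$\Psi(c-\varepsilon)\le\frac kn\ln Z\le\Psi(c+\varepsilon).$$

**Theorem 2.** For every $k\ge k_0$ there is $\delta_0>0$ such that for $d=d_c+\delta$ with $0<\delta<\delta_0$, w.h.p.
$$(1-k^{-1/2})\frac{\delta^2}{8k\ln^22}\ \le\ \varphi(d)-\frac1n\ln Z\ \le\ (1+k^{-1/2})\frac{\delta^2}{8k\ln^22}.$$

Theorem 1 reduces the gap in (1) from $2\ln2-1\approx0.39$ to $O(\ln k/k)$. In particular, condensation occurs strictly before the colourability threshold, which [7] left open.

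Since $Z^{1/n}\le k$, the bounds on $\frac1n\ln Z$ also hold for all limit points of $\ln\mathbb EZ^{1/n}$. Theorem 2 therefore replaces the strict inequality of [7] by a two-sided estimate. The free energy is differentiable at $d_c$ and leaves $\varphi$ quadratically.

The upper bounds in Theorem 1 follow quickly from the known interpolation bound. The new contributions are the lower bounds in Theorem 1 and the matching bounds in Theorem 2. I do not prove that the threshold sequence of [2] converges for fixed $k$ (see [16] for that problem), nor that $\mathbb EZ^{1/n}$ converges in the condensed phase.

### Method

We apply the second moment method to a weighted count of colourings. The weight penalises vertices that can be recoloured on their own. Weighted second moments go back to Achlioptas and Peres [4]. Coja-Oghlan and Panagiotou [10] passed condensation in NAE-SAT by counting solutions with atypically few free variables.

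Our weight has mean one conditionally on the degree of a vertex, so we need not condition on the degree sequence. A decoupling inequality (Lemma 4) then reduces the weighted moments to computations at a single vertex.

## 2. Preliminaries

Throughout, $k$ is large, $L=\ln k$, and $d=(2k-1)L-c$ with $0\le c\le2$. Constants in $O(\cdot)$ are absolute, and $\tilde O(\cdot)$ also hides a fixed power of $L$. The notation $o(\cdot)$ refers to $n\to\infty$. The symbol $C_k$ denotes positive constants that may depend on the fixed parameters but not on $n$. Expanding the logarithm gives
$$k\varphi(d)=c/2+O(L/k).\tag{3}$$

### 2.1 Two quoted tools

**Sharp threshold** ([1]; see [7, Lemma 5.6]). For fixed $b>0$, the property $Z\ge b^n$ has a sharp threshold sequence. In particular, if it has probability bounded away from zero in $G(n,d/n)$, then it holds w.h.p. in $G(n,d'/n)$ for every $d'<d$.

**Interpolation** ([12]; see [14, Theorem 2.4], with one level). Let $Z_\beta\ge Z$ be the Potts partition function, in which each monochromatic edge costs a factor $e^{-\beta}=1-t$. Let $\mu_1,\mu_2,\dots$ be i.i.d. probability vectors on $[k]$ with any law $\pi$, and let $D\sim\mathrm{Po}(d)$ be independent of them. For $0<y<1$,
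$$
\limsup_{n\to\infty}\frac yn\,\mathbb E\ln Z_\beta\le
\mathbb E\ln\mathbb E\Big[\Big(\sum_{i=1}^k\prod_{j\le D}(1-t\mu_j(i))\Big)^y\,\Big|\,D\Big]
-\frac d2\ln\mathbb E\big(1-t\langle\mu_1,\mu_2\rangle\big)^y .
$$
Moreover $\ln Z_\beta=\mathbb E\ln Z_\beta+o(n)$ w.h.p. [6, Proposition 2.1].

We use the following consequence. Suppose that $\pi$ is invariant under permutations of the colours. Put
$$V=\sum_{i=1}^k\prod_{j\le D}(1-\mu_j(i)),\qquad W=1-\langle\mu,\mu'\rangle.$$
Under $\mathbb E_*$, let $D\sim\mathrm{Po}(d)$, let the $\mu_j$ be i.i.d. with law $\nu(d\mu)=\frac k{k-1}(1-\mu(1))\pi(d\mu)$, and let $(\mu,\mu')$ have law $\frac k{k-1}W\,\pi\otimes\pi$. Define
$$\Lambda(\gamma)=\ln\mathbb E_*V^{-\gamma}-\tfrac d2\ln\mathbb E_*W^{-\gamma}.$$
For $y=1-\gamma$, symmetry gives
$$\mathbb E[V^y\mid D]=k(1-1/k)^D\,\mathbb E_*[V^{-\gamma}\mid D],\qquad \mathbb EW^y=(1-1/k)\,\mathbb E_*W^{-\gamma}.$$
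Let $\beta\to\infty$ and apply Jensen's inequality in $D$. For all $0<\gamma<1$ and $\eta>0$ we obtain, w.h.p.,
$$\frac1n\ln Z\le\frac{\varphi(d)+\Lambda(\gamma)}{1-\gamma}+\eta.\tag{4}$$

### 2.2 Coupon collecting

Let $q(D)$ be the probability that $D$ independent uniform draws from $k-1$ colours miss some colour.

**(Q1)** For i.i.d. draws from any law on $k-1$ colours, the probability of missing a colour is at least $q(D)$.

To see this, condition on which draws fall in a given pair of colours. Both colours are most likely to appear when they are equally likely. So averaging two probabilities cannot increase the chance of a miss, and repeated averaging converges to the uniform law.

**(Q2)** Put $\bar q(t)=\mathbb E\,q(\mathrm{Po}(t))=1-(1-e^{-t/(k-1)})^{k-1}$. Then
$$\bar q(t)=\frac{1+O(L/k)}k\ \text{ for }t=d+O(L),\qquad \bar q(t)\le\frac2k\ \text{ for }t=d+O(\sqrt d).$$
Also $\mathbb E[q(\mathrm{Po}(d))^2]=O(k^{-2})$, because $q(D)\le k(1-\frac1{k-1})^D$.

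### 2.3 Divergence

Let $J(t)=t\ln t-t+1$. For nonnegative vectors put
$$K(\mu\|\bar\mu)=\sum_i\bar\mu_iJ(\mu_i/\bar\mu_i),\qquad|\mu|=\sum_i\mu_i,$$
with the usual conventions at zero. Merging or deleting coordinates does not increase $K$. For scalars, $K(a\|b)\ge ta-e^tb$ for every $t$. The standard inequality $K(\mu\|\bar\mu)\ge\|\sqrt\mu-\sqrt{\bar\mu}\|_2^2$ gives
$$
\big(\sqrt{|\mu|}-\sqrt{|\bar\mu|}\big)^2\le K(\mu\|\bar\mu),\qquad
\Big\|\frac\mu{|\mu|}-\frac{\bar\mu}{|\bar\mu|}\Big\|_1^2\le\frac{16K(\mu\|\bar\mu)}{|\bar\mu|}.\tag{5}
$$

For a probability vector $p$ on $N$ points, write $h(p)=K(p\|u)$, where $u$ is uniform. We use Pinsker's inequality $\|p-u\|_1^2\le2h(p)$ and the variational inequality
$$h(p)\ge\sum_i p_if_i-\ln\sum_i u_ie^{f_i}.\tag{6}$$
If $\max_i p_i\le M$ and $NM>e$, then
$$\|p-u\|_2^2\le\frac{M\,h(p)}{\ln(NM)-1}.\tag{7}$$
Indeed, $J(t)/(t-1)^2=\int_0^1\frac{1-s}{1+s(t-1)}\,ds$ is decreasing in $t$, and at $t=NM$ it is at least $(\ln(NM)-1)/(NM)$.

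The next lemma is a weak form of a bound of Agrawal [5].

**Lemma 3.** If $\mathbf N$ is multinomial with $R$ cells and $T=K(\mathbf N\|\mathbb E\mathbf N)$, then $\mathbb Ee^{T/2}\le3^R$.

*Proof.* For two cells, Chernoff's bound gives $\mathbb P(T\ge t)\le2e^{-t}$, so $\mathbb Ee^{T/2}\le3$. In general, the chain rule splits $T$ into the two-cell statistic of $N_1$ and the statistic of the remaining counts given $N_1$. Induct on $R$. ∎

### 2.4 Decoupling

Partition $[n]$ into at most $k^2$ types, with $n_x$ vertices of type $x$. Let $\sim$ be a symmetric irreflexive relation on types. Draw $m$ edges independently and uniformly from the ordered pairs of vertices whose types are related.

For a vertex $v$ of type $x=x(v)$, let $N_v=(N_{v,y})_{y\sim x}$ count the edges joining $v$ to each type, and put $\bar\mu_x=\mathbb EN_v$. Write $\mathrm{Po}(\mu)$ for a vector of independent Poisson variables with mean vector $\mu$.

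**Lemma 4.** Let the functions $f_x$ take values in $[1/4,4]$. Put
$$F_x(\mu)=\mathbb Ef_x(\mathrm{Po}(\mu)),\qquad \Gamma_x=\sup_\mu\Big\{\ln F_x(\mu)-\tfrac14K(\mu\|\bar\mu_x)\Big\}.$$
Then, with $C_k$ depending only on $k$,
$$\mathbb E\prod_vf_{x(v)}(N_v)\le C_k\exp\Big(\sum_xn_x\Gamma_x\Big).$$

*Proof.* Let $m_{xy}$ count the edges of type $(x,y)$, and put $M_{xy}=m_{xy}+m_{yx}$ and $M_x=(M_{xy})_{y\sim x}$. Given these counts, all endpoints are independent and uniform within their types.

Hence different types are conditionally independent. The vectors $N_v$ of type $x$ are distributed as i.i.d. $\mathrm{Po}(\mu)$ vectors conditioned to sum to $M_x$, for any $\mu$ that makes this event possible. Consequently
$$\mathbb E\Big[\prod_{v:x(v)=x}f_x(N_v)\,\Big|\,M\Big]=F_x(\mu)^{n_x}\,\frac{\mathbb P(\tilde H=M_x)}{\mathbb P(H=M_x)}.\tag{8}$$
Here $H\sim\mathrm{Po}(n_x\mu)$, and $\tilde H$ is a sum of $n_x$ i.i.d. vectors from the *tilted law*, whose density with respect to $\mathrm{Po}(\mu)$ is $f_x/F_x(\mu)\in[1/16,16]$.

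Take $\mu=M_x/n_x$. By Stirling's formula the denominator is at least $C_k^{-1}\prod_y(1+n_x\mu_y)^{-1/2}$.

In the numerator, replace one summand by a $\mathrm{Po}(\mu)$ vector, at the cost of a factor 16. The law of every other summand is a mixture in which $\mathrm{Po}(\mu)$ has weight $1/16$. The largest atom of a scalar $\mathrm{Po}(t)$ is $O((1+t)^{-1/2})$. So with $B=1+\mathrm{Bin}(n_x-1,1/16)$, the numerator is at most $C_k\mathbb E\prod_y(1+B\mu_y)^{-1/2}$. The ratio in (8) is therefore at most $C_k\mathbb E(n_x/B)^{k^2/2}$, which is bounded in terms of $k$ by Chernoff's inequality.

Finally, by the definition of $\Gamma_x$ and the merging property of $K$,
$$
\sum_xn_x\big(\ln F_x(M_x/n_x)-\Gamma_x\big)\le\tfrac14\sum_{x,y}K(M_{xy}\|\mathbb EM_{xy})\le\tfrac12\sum_{x,y}K(m_{xy}\|\mathbb Em_{xy}).
$$
Apply Lemma 3 to the multinomial vector $(m_{xy})$. ∎

## 3. The weight and its first moment

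In Sections 3–5 we assume $1\le c\le2$. Fix $\theta\in[0,1/2]$ and put $\lambda=1-\theta$. For $N\in\mathbb N_0^{k-1}$, let $A(N)$ be the indicator that some coordinate of $N$ vanishes, and define
$$\psi(N)=1-\theta\big(A(N)-q(|N|)\big)\in[\lambda,3/2].$$

Given a proper colouring $\sigma$ of a multigraph, let $N_v$ count the edges from $v$ to each of the other $k-1$ colour classes. Call $v$ *free* if $A(N_v)=1$. Put
$$X(\sigma)=\sum_vA(N_v),\qquad w(\sigma)=\prod_v\psi(N_v).$$

By (Q1), $\mathbb E\psi(\mathrm{Po}(\mu))\le1$ for every $\mu$. Now let $N$ have i.i.d. $\mathrm{Po}(d/(k-1))$ coordinates, and abbreviate $q=q(|N|)$. Then $\psi$ has conditional mean 1 given $|N|$. By (Q2),
$$\alpha:=\mathbb E[\psi A]=\bar q(d)-\theta\,\mathbb E[q(1-q)]=\frac\lambda k+O(L/k^2),\tag{9}$$
$$\kappa:=\mathbb E[\psi\ln\psi]=\mathbb E\big[qJ(\lambda+\theta q)+(1-q)J(1+\theta q)\big]=\frac{J(\lambda)}k+O(L/k^2).\tag{10}$$
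Since $J(t)\le(t-1)^2/(2\lambda)$ for $t\ge\lambda$, we also have
$$\kappa\le\theta^2\bar q(d)/(2\lambda).\tag{11}$$

Call $\sigma:[n]\to[k]$ *balanced* if all class sizes are within $\sqrt n$ of $n/k$. Call it *regular* if it is balanced, proper, and satisfies
$$|\ln w(\sigma)-\kappa n|\le n^{2/3},\qquad|X(\sigma)-\alpha n|\le n^{2/3}.$$

Let $G_{n,m}$ be the multigraph whose $m$ edges are independent uniform elements of $[n]^2$. A loop rules out every colouring. Write $\mathbb E_{\sigma,m}$ for expectation conditional on $\sigma$ being proper.

**Lemma 5.** For balanced $\sigma$ and every $m$, we have $\mathbb E_{\sigma,m}w(\sigma)\le C_k$. If $|m-dn/2|\le\sqrt n$ and $n$ is large, then also $\mathbb E_{\sigma,m}[w(\sigma);\ \sigma\text{ regular}]\ge1/C_k$.

*Proof.* The upper bound is Lemma 4 with the colours as types.

For the lower bound, Chebyshev's inequality shows that with probability at least $1/2$, all counts $M_{ij}$ with $i\ne j$ lie within $C_k\sqrt n$ of $dn/(k(k-1))$. Fix such counts, and use (8) with all coordinates of $\mu$ equal to $d/(k-1)$. Then $F(\mu)=1$.

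The tilted law is symmetric and gives $|N|$ the law $\mathrm{Po}(d)$, so its mean is $\mu$. It has full support and finite variance. By the lattice local limit theorem, both probabilities in (8) have order $n^{-(k-1)/2}$. Thus $\mathbb E_{\sigma,m}[w\mid M]\ge1/C_k$.

Now reweight the conditional law given $M$ by $w$. The $N_v$ become i.i.d. tilted vectors conditioned on an event of probability at least $n^{-C_k}$. Under the tilted law, $\ln\psi$ and $A$ are bounded and have means $\kappa$ and $\alpha$. By Hoeffding's inequality, $\sigma$ is regular with probability $1-o(1)$ under the reweighted law. ∎

## 4. Overlap matrices

For a nonnegative $k\times k$ matrix $\rho$ whose entries sum to $k$, put
$$I(\rho)=h(\rho/k),\qquad\Delta(\rho)=-I(\rho)+\frac d2\ln\Big(1+\frac{\|\rho\|_2^2-1}{(k-1)^2}\Big),$$
where the norm is entrywise. This is the exponent of the unweighted second moment [3, 11]. We need a bound on it with enough margin to pay for the weights. Call a row *heavy* if it has an entry larger than $0.55$, and *light* otherwise.

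Define $g(s)=s\ln(ks)-s-1.01Ls^2$. Then
$$
\begin{aligned}
g(s)&\ge10s&&\text{for } e^{12}/k\le s\le0.45,\\
g(s)&=s\ln(ks)-s+O(L/k^2)&&\text{for } 0\le s\le e^{12}/k.
\end{aligned}\tag{12}
$$
For the first line, note that $g(s)/s$ is concave and at least 10 at both endpoints. In particular $g(s)\ge10s-O(1/k)$ on $[0,0.45]$.

**Lemma 6.** Let $\rho$ be doubly stochastic.

(a) If $k\Delta(\rho)\ge-1/3$, then either all entries of $\rho$ are at most $0.01$, or all rows are heavy.

(b) If all rows are heavy, with largest entries $1-s_i$, then
$$k\Delta(\rho)\le-k\varphi(d)+\sum_i\big(-g(s_i)+4Ls_i/k\big).$$

*Proof.* For a probability vector $p$ on $[k]$, let $\xi(p)=\frac k{k-1}\|p-u\|_2^2\in[0,1]$. Its average over the rows $\rho_i$ is $\bar\xi=(\|\rho\|_2^2-1)/(k-1)$. Bounding the second derivative of the logarithm gives
$$\ln\Big(1+\frac{\bar\xi}{k-1}\Big)\le\bar\xi\ln\frac k{k-1}+\frac{\bar\xi(1-\bar\xi)}{2(k-1)^2}.$$
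Since $\frac d2\ln\frac k{k-1}=L-\varphi$ and $kI(\rho)=\sum_ih(\rho_i)$, it follows that
$$k\Delta\le-\sum_i\big(h(\rho_i)-L\xi(\rho_i)\big)-k\varphi\bar\xi+L\bar\xi(1-\bar\xi).\tag{13}$$
Here $0\le k\varphi\le2$ by (3).

*Light rows.* By (7), a light row satisfies $h(p)-L\xi(p)\ge0.445\,h(p)$.

*Heavy rows.* Up to order, write $p=(1-s,sp')$, where $s<0.45$ and $p'$ is a probability vector on $k-1$ points. The entropy $L-h(p)$ of $p$ is at most $s-s\ln s+sL-s\,h(p')$. Also
$$1-\xi(p)\ge1-\|p\|_2^2=2s-s^2-s^2\|p'\|_2^2,$$
and (7) gives $L\|p'\|_2^2\le L/(k-1)+1.1h(p')$. Combining these,
$$h(p)-L\xi(p)\ge g(s)+\tfrac12s\,h(p').\tag{14}$$
Furthermore $1-\xi(p)\le3s$. Part (b) now follows from (13) and (14), since
$$-k\varphi\bar\xi+L\bar\xi(1-\bar\xi)\le-k\varphi+(L+2)(1-\bar\xi).$$

For (a), suppose there are $\ell$ heavy rows and $t=k-\ell\ge1$ light rows. Put
$$S=\sum_{\rm heavy}s_i,\qquad \mathcal H=\sum_{\rm light}h(\rho_i),\qquad \mathcal H'=\sum_{\rm heavy}s_ih(\rho_i').$$
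We have $k\bar\xi\le\ell+\mathcal H/L$ and $k(1-\bar\xi)\le t+3S$. Hence (12)–(14) give
$$k\Delta\le-0.44(\mathcal H+\mathcal H')-9S+O(\ell/k)+\frac Lk\min(\ell,t).\tag{15}$$
The large entries of the heavy rows lie in $\ell$ distinct columns. Call these columns heavy and the other $t$ columns light.

*Case $\ell=0$.* If $k\Delta\ge-1/3$, then (15) gives $\mathcal H\le1$. Since $h(\rho_i)\ge J(k\rho_{ij})/k$, all entries are at most $0.01$.

*Case $\ell\ge1$ and $t\ge\sqrt k$.* The light rows put total mass at most $S$ in the heavy columns. Apply (6) to each light row, with $f=-5$ on the heavy columns and $f=0$ elsewhere. This gives $\mathcal H\ge0.99\,\ell t/k-5S$. The last two terms of (15) are $O(k^{-1/2})\,\ell t/k$. Since $\ell t/k\ge1-1/k$, we get $k\Delta\le-0.4$.

*Case $1\le t<\sqrt k$.* Apply (6) to each light row and to each $\rho'_i$, with $f=L/2$ on the light columns and $f=0$ elsewhere. Each logarithmic term is at most 1, and the light columns have total mass $t$. Hence $\mathcal H+\mathcal H'\ge Lt/2-t-S$, and (15) gives $k\Delta<-1$. ∎

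## 5. The second moment

Fix $m$ with $|m-dn/2|\le\sqrt n$, and put
$$\mathcal Z=k^n(1-1/k)^m=e^{\varphi(d)n+o(n)}.$$
A balanced $\sigma$ is proper in $G_{n,m}$ with probability of order $(1-1/k)^m$, and a positive fraction of all maps are balanced. So Lemma 5 gives
$$\mathcal Z/C_k\le\mathbb E\sum_{\sigma\text{ regular}}w(\sigma)\le C_k\mathcal Z.\tag{16}$$

For balanced $\sigma,\tau$, let $r_{ij}=|\sigma^{-1}(i)\cap\tau^{-1}(j)|/n$ and $\rho=kr$. Both maps are proper with probability $z^m$, where
$$1-O(1/k)\le z\le1-\frac2k+\|r\|_2^2=\Big(1-\frac1k\Big)^2\Big(1+\frac{\|\rho\|_2^2-1}{(k-1)^2}\Big).$$
Write $\mathbb E_{\sigma,\tau}$ for expectation conditional on this event. This is the setting of Lemma 4. The types are $x=(\sigma(v),\tau(v))$, and two types are related when they differ in both coordinates. We have
$$\bar\mu_x(y)=\frac{2m\,r_y}{nz}\quad(y\sim x),\qquad|\bar\mu_x|=d+O(L).\tag{17}$$

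Let $P(\rho)\le e^{-nI(\rho)}$ be the probability that two independent uniform maps have overlap $\rho$. Pairs of regular colourings with overlap $\rho$ contribute at most
$$\mathcal Z^2P(\rho)\Big(1+\frac{\|\rho\|_2^2-1}{(k-1)^2}\Big)^m\,\mathbb E_{\sigma,\tau}\big[w(\sigma)w(\tau);\text{ both regular}\big]\tag{18}$$
to the weighted second moment.

We divide the pairs into three classes. A pair is *central* if all $\rho_{ij}\le0.02$. Otherwise choose a doubly stochastic matrix $\hat\rho$ closest to $\rho$. Balance implies $\|\rho-\hat\rho\|=o(1)$ uniformly. The pair is *near* if all rows of $\hat\rho$ are heavy, and *far* otherwise.

### Far pairs

By (10), $2k\kappa\le2J(1/2)+O(L/k)<0.31$. Lemma 6(a) and regularity therefore bound (18) by
$$\mathcal Z^2\exp\big((0.31-\tfrac13)n/k+o(n)\big).$$
There are polynomially many overlaps, so far pairs contribute $o(\mathcal Z^2)$.

### Central pairs

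**Lemma 7.** For a central pair, $\mathbb E_{\sigma,\tau}[w(\sigma)w(\tau)]\le C_ke^{nI(\rho)/4}$.

*Proof.* Fix a type $x$. The vector $N_v$ is a $(k-1)\times(k-1)$ array, and we take
$$f_x=\psi(\text{row sums})\,\psi(\text{column sums})\in[1/4,9/4].$$
Let $\bar p=\bar\mu_x/|\bar\mu_x|$, and let $u$ be uniform on the cells of the array. The vector $\bar p$ is the normalised restriction of $r$ to these cells. Hence, by Pinsker's inequality,
$$\|\bar p-u\|_1^2\le9\Big(\sum_{i,j}|r_{ij}-k^{-2}|\Big)^2\le18\,I(\rho).$$
By Lemma 4 it therefore suffices to prove that for every $\mu$,
$$\ln F_x(\mu)\le\tfrac14K+2k^{-1/2}\|\bar p-u\|_1^2,\qquad\text{where }K=K(\mu\|\bar\mu_x).\tag{19}$$

Since $F_x\le9/4$, we may assume $K\le4$. Then $|\mu|=d+O(\sqrt d)$ by (5). With $D\sim\mathrm{Po}(|\mu|)$, (Q2) gives
$$F_x(\mu)\le\mathbb E(1+q(D)/2)^2\le1+3/k.$$
So we may even assume $K\le12/k$. By (5), $p=\mu/|\mu|$ then satisfies $\|p-\bar p\|_1\le0.1/k$.

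A *cross* is the union of a row and a column of the array. By balance and centrality, every cross has $\bar p$-mass at least $(2-0.06-o(1))/k$. Therefore every cross has mass at least $1.8/k$ under each measure $p_t=u+t\omega$, where $\omega=p-u$ and $0\le t\le1$.

Let $G_D(p)$ be the probability that $D$ independent draws from $p$ miss some row and also miss some column. Then $G_D(u)=q(D)^2$. Expanding the product $f_x$ and applying (Q1) to the two linear terms gives
$$F_x(\mu)\le1+\theta^2\,\mathbb E\big[G_D(p)-G_D(u)\big].\tag{20}$$

The polynomial $G_D$ is invariant under row and column permutations, and $\sum_y\omega_y=0$. So $\frac d{dt}G_D(p_t)$ vanishes at $t=0$. Moreover,
$$\frac{d^2}{dt^2}G_D(p_t)=D(D-1)\sum_{y,y'}\omega_y\omega_{y'}\,a_t(y,y'),$$
where $a_t(y,y')$ is the probability of the same event when the first two draws are $y,y'$ and the others have law $p_t$.

As $\sum_y\omega_y=0$, we may subtract from $a_t(y,y')$ the corresponding probability with the draw $y$ omitted. Omitting $y$ matters only if the $D-2$ random draws miss a cross formed with the row of $y$ or with the column of $y$. There are at most $2k$ such crosses. Thus the difference is at most $2k(1-1.8/k)^{D-2}$ in absolute value.

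Taylor's formula and averaging over $D$ now give
$$\mathbb E\big[G_D(p)-G_D(u)\big]\le k|\mu|^2e^{-1.8|\mu|/k}\|\omega\|_1^2\le k^{-1/2}\|\omega\|_1^2,$$
because $k|\mu|^2e^{-1.8|\mu|/k}=O(L^2k^{-0.6})$. Finally, $\|\omega\|_1^2\le2\|\bar p-u\|_1^2+32K/|\bar\mu_x|$ by (5). Together with (20), this proves (19). ∎

For a central pair, (7) applied to $r$ gives $\|\rho\|_2^2-1\le0.03\,kI(\rho)/L$. So the $m$-th power in (18) is at most $e^{nI(\rho)/4}$. By Lemmas 7 and 3, the central pairs contribute at most
$$C_k\mathcal Z^2\sum_\rho P(\rho)e^{nI(\rho)/2}\le3^{k^2}C_k\mathcal Z^2.$$

### Reduction to near pairs

**Proposition 8.** Let $m=m_n$ satisfy $|m-dn/2|\le\sqrt n$. Let $Y$ be the sum of $w(\sigma)$ over some set of regular colourings of $G_{n,m}$, which may depend on the graph. Suppose that $\mathbb EY\ge\mathcal Z/C_k$, and that near pairs contribute at most $C_k\mathcal Z^2$ to $\mathbb EY^2$. Then for all $d'<d$ and $\eta>0$, w.h.p. $G(n,d'/n)$ has at least $e^{(\varphi(d)-\kappa-\eta)n}$ proper $k$-colourings.

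*Proof.* The bounds above give $\mathbb EY^2\le C_k(\mathbb EY)^2$. By the Paley–Zygmund inequality, $Y\ge\mathbb EY/2$ with probability bounded away from zero. Each regular colouring has weight $e^{\kappa n+o(n)}$. So on this event there are at least $e^{(\varphi(d)-\kappa)n-o(n)}$ colourings.

Fix $d''\in(d',d)$. W.h.p. $G_{n,m}$ has $m-o(n)$ distinct non-loop edges, and given their number they form a uniform graph. Hence $G(n,d''/n)$ can be coupled to be a subgraph of $G_{n,m}$ w.h.p. The sharp threshold result of §2.1 finishes the proof. ∎

## 6. Proof of Theorem 1

**Lemma 9.** Near pairs of regular colourings contribute at most
$$\mathcal Z^2\exp\Big(\frac nk\Big[J(\lambda)+\lambda\ln2-\frac c2+O(L/k)\Big]+o(n)\Big)$$
to the weighted second moment.

*Proof.* It suffices to bound (18) for one overlap. Permute the colours of $\tau$ so that $\hat\rho_{ii}=1-s_i>0.55$ for all $i$. Put $\zeta=\lambda/2\in[1/4,1/2]$. If both colourings are regular, then
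$$w(\sigma)w(\tau)\le e^{2\kappa n+o(n)}\,\zeta^{X(\sigma)-\alpha n}.\tag{21}$$
We bound $\mathbb E_{\sigma,\tau}\zeta^{X(\sigma)}$ by Lemma 4, with $f_x=\zeta^{A(\text{row sums})}$. Thus $F_x(\mu)=1-(1-\zeta)\mathbb P_\mu(A=1)$, and $\Gamma_x\le0$. Again write $K=K(\mu\|\bar\mu_x)$.

*Diagonal types.* We claim that
$$\Gamma_{ii}\le-(1-\zeta)/k+O(L/k^2).$$
Vectors $\mu$ with $K\ge4/k$ clearly obey this bound. For all other $\mu$, (5) and (17) give $|\mu|=d+O(L)$. Then (Q1) and (Q2) give $\mathbb P_\mu(A=1)\ge1/k-O(L/k^2)$, which proves the claim.

*Types $(i,j)$ with $i\ne j$.* Let $b$ and $\bar b$ be the masses that $\mu$ and $\bar\mu_{ij}$ give to neighbours of $\sigma$-colour $j$. Such a neighbour cannot have $\tau$-colour $j$, so (17) gives $\bar b\le3Ls_j+o(1)$. Since $\mathbb P_\mu(A=1)\ge e^{-b}\ge1-b$, we have
$$\ln F_{ij}(\mu)\le\ln\big(\zeta+(1-\zeta)b\big)\le\ln\zeta+3b.$$
On the other hand, $K\ge K(b\|\bar b)\ge12b-e^{12}\bar b$. Therefore
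$$\Gamma_{ij}\le\min\{0,\ \ln\zeta+e^{12}Ls_j\}+o(1).$$

The off-diagonal entries of column $j$ of $\hat\rho$ sum to $s_j$. Combining these bounds with Lemma 6(b), we obtain
$$
k\Delta(\rho)+\sum_{i,j}\rho_{ij}\Gamma_{ij}\le-k\varphi-(1-\zeta)+O(L/k)+\sum_jT(s_j)+o(1),
$$
where
$$T(s)=-g(s)+5Ls/k+s\min\{0,\ \ln\zeta+e^{12}Ls\}.$$
By (12), $T(s)\le0$ for $e^{12}/k\le s\le0.45$. For smaller $s$,
$$T(s)\le s-s\ln(ks/\zeta)+O(L/k^2)\le\zeta/k+O(L/k^2).$$
Using (3), we conclude that
$$k\Delta(\rho)+\sum_{i,j}\rho_{ij}\Gamma_{ij}\le-c/2+\lambda-1+O(L/k)+o(1).$$
By (9) and (10), the remaining factors in (21) add $2J(\lambda)-\lambda\ln(\lambda/2)+O(L/k)$ to the coefficient of $n/k$. The total is $J(\lambda)+\lambda\ln2-c/2+O(L/k)$. ∎

**Lower bounds.** Let $1+\varepsilon\le c\le2$. Take $\lambda=a(c-\varepsilon)$ if $c-\varepsilon\le2\ln2$, and $\lambda=1$ otherwise. By (2), in both cases
$$J(\lambda)+\lambda\ln2\le\frac{c-\varepsilon}2,\qquad\Psi(c-\varepsilon)=\frac{c-\varepsilon}2-J(\lambda).$$
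Work at degree $d+\varepsilon/2$, and let $Y$ be the total weight of all regular colourings. If the constant $C$ in $\varepsilon$ is large enough, the exponent in Lemma 9 is negative. Together with (16), this verifies the hypotheses of Proposition 8. By (3) and (10),
$$k\big(\varphi(d+\varepsilon/2)-\kappa\big)=\Psi(c-\varepsilon)+\varepsilon/4+O(L/k)>\Psi(c-\varepsilon).$$
This proves the lower bound in (b). Colourability for all $c\ge1+\varepsilon$ follows by monotonicity.

**Upper bounds.** In (4), let $\pi$ be uniform on the $k$ vertices of the simplex. Under $\mathbb E_*$ we have $W=1$, and $V-1$ is the number of colours missed by $\mathrm{Po}(d)$ uniform draws from $k-1$ colours. Hence $\Lambda(\gamma)\le-(1-2^{-\gamma})\bar q(d)$. With $y=1-\gamma$ and $C$ large,
$$k\,\frac{\varphi(d)+\Lambda(\gamma)}{1-\gamma}\le\frac{(c+\varepsilon/2)/2-1+2^{y-1}}y.$$
For $c\ge1$, the infimum over $y$ is $\Psi(c+\varepsilon/2)<\Psi(c+\varepsilon)$. This proves the upper bound in (b).

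For $c=1-\varepsilon$, the right side is negative when $y$ is small. So $Z<1$, that is $Z=0$, w.h.p. Monotonicity completes (a). ∎

## 7. Proof of Theorem 2

The error in Lemma 9 is too large when $k$ is fixed and $d\downarrow d_c$. We replace that lemma by a comparison with the ordinary planted model, whose cluster size is computed exactly in [7].

### 7.1 Results used from [7]

Let $1\le c\le2$. Define the cluster
$$\mathcal C(G,\sigma)=\{\tau\text{ proper}:\ |\sigma^{-1}(i)\cap\tau^{-1}(i)|\ge0.51\,n/k\text{ for all }i\}.$$
In the *planted model of degree $d$*, the map $\sigma$ is uniform among balanced maps. Each bichromatic pair independently carries $\mathrm{Po}(p)$ edges, where $p=dk/((k-1)n)$. Up to total variation distance $o(1)$, this is the model of [7] conditioned on an event of probability bounded away from zero. So their w.h.p. statements apply.

**(B1)** ([7, Theorem 2.1, Proposition 4.4, Lemmas 7.1, 7.2, 7.8].) The unique frozen fixed point $\pi_d$ is colour-symmetric. It gives total mass $q^*=1-(1+o_k(1))/k$ to the vertices of the simplex. In the notation of §2.1, its Bethe free entropy is
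$$\mathcal B(d)=\mathbb E_*\ln V-\tfrac d2\,\mathbb E_*\ln W.$$
The function $\mathcal B$ is $\tilde O(k^{-2})$-Lipschitz, and $\mathcal B(d_c)=\varphi(d_c)$.

**(B2)** ([7, Proposition 4.5].) In the planted model, $\frac1n\ln|\mathcal C(G,\sigma)|\to\mathcal B(d)$ in probability.

**(B3)** In the planted model, w.h.p. there are lists $\mathcal L(v)\ni\sigma(v)$, determined by $(G,\sigma)$, with these properties:

- $\mathcal C(G,\sigma)$ is the set of proper colourings with $\tau(v)\in\mathcal L(v)$ for all $v$.
- Each colour class has at most $2n/k^2$ vertices with $|\mathcal L(v)|\ge2$.
- All but $\tilde O(n/k^2)$ of the vertices with $|\mathcal L(v)|\ge2$ are *simple*. This means that $|\mathcal L(v)|=2$ and that $\mathcal L(v)$ is disjoint from the lists of all neighbours of $v$.

These are the lists $L'$ of [7, §8.2]. The first property follows from Proposition 8.7, Fact 8.9 and Lemma 8.10 there. By their Lemma 8.12 and Proposition 8.15, the components formed by edges with intersecting lists have the statistics of their branching process. Its root has a list of size at least two with probability $1-q^*$, independently of its colour. The list has size at least three with probability $\tilde O(k^{-2})$. A root with a list of size two has $\tilde O(1/k)$ children in expectation (Corollary 7.5 and the proof of Lemma 7.6). This gives the other two properties.

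From now on $d=d_c+\delta$, with $\delta>0$ small in terms of $k$. By (B1),
$$\mathcal B(d)-\varphi(d)=\big(1+\tilde O(1/k)\big)\frac\delta{2k}.\tag{22}$$

### 7.2 The upper bound on $Z$

Use (4) with $\pi=\pi_d$. We have
$$\Lambda(0)=0,\qquad\Lambda'(0)=-\mathcal B(d),\qquad\Lambda''(0)=\operatorname{Var}_*\ln V-\tfrac d2\operatorname{Var}_*\ln W.$$

Call $\mu$ *hard* if it is a vertex of the simplex, and *soft* otherwise. For $i=1,2$, put $b_i=\mathbb E_\nu|\ln(1-\mu(1))|^i$. Only soft vectors contribute, and $(1-t)|\ln(1-t)|^i=O(t)$. By symmetry,
$$b_i=O\big(\mathbb E_\pi[\mu(1);\ \mu\text{ soft}]\big)=O(k^{-2}).$$

Let $U=\prod_{j\le D}(1-\mu_j(1))$. Let $R$ be the number of colours $i\ne1$ such that no $\mu_j$ is the point mass at $i$. Then $R\sim\mathrm{Bin}(k-1,e^{-dq^*/(k-1)})$. Also $U\le V\le1+R$ and $U\le1$. Consequently
$$\mathbb E_*\ln^2V\le\mathbb E_*\ln^2U+\mathbb E_*\ln^2(1+R)=db_2+(db_1)^2+\frac{\ln^22}k+O(L/k^2).$$

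For the edge term, the pairs with exactly one hard vector give $\mathbb E_*\ln^2W\ge2q^*b_2$. Since $W|\ln W|\le\langle\mu,\mu'\rangle$, we also have
$$\mathbb E_*|\ln W|\le2\,\mathbb E_{\pi\otimes\pi}\big[\langle\mu,\mu'\rangle;\ \mu\text{ or }\mu'\text{ soft}\big]=O(k^{-2}).$$
The terms $db_2$ cancel up to $O(L/k^2)$, and so
$$\Lambda''(0)\le v:=(1+k^{-2/3})\frac{\ln^22}k.$$

We have $V\le k$, $W\le1$, $\mathbb E_*V^{-1}\le\mathbb E_*U^{-1}\le e^{d/(k-1)}$ and $\mathbb E_*W^{-1}\le2$. Hence $\Lambda'''$ is bounded on $[0,1/2]$ in terms of $k$ alone. Taking $\gamma=(\mathcal B(d)-\varphi(d))/v$ gives
$$\frac{\varphi(d)+\Lambda(\gamma)}{1-\gamma}\le\varphi(d)-\frac{(\mathcal B(d)-\varphi(d))^2}{2v}+C_k'\delta^3,$$
where $C'_k$ depends only on $k$. With (4) and (22), this proves the first inequality of Theorem 2.

### 7.3 The weight shrinks the cluster

Let $\theta>0$ be small in terms of $k$. Call a regular colouring *good* if
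$$\frac1n\ln|\mathcal C(G,\sigma)|\le\mathcal B_\theta:=\mathcal B(d)-(1-k^{-2/3})\frac{\theta\ln2}k.$$

**Lemma 10.** In the planted model of degree $d$,
$$\mathbb E[w(\sigma);\ \sigma\text{ regular but not good}]=o(1).$$

*Proof.* Given $\sigma$, let $G$ have the planted law reweighted by $w$. The normalising constant is at most $C_k$ by Lemma 5. So it suffices to show that $\sigma$ is regular but not good in $G$ with probability $o(1)$.

*Step 1: a coupling.* We have $0\le q(D)-q(D+1)\le1/(k-1)$. Thus adding a bichromatic edge $e$ changes $\psi$ at each endpoint by an amount in $[-\theta/(k-1),\theta]$. Since $\psi\ge1/2$,
$$1-5\theta/k\le\frac{w(G+e)}{w(G)}\le1+6\theta.$$
Put $p_-=(1-5\theta/k)p$ and $p_+=(1+6\theta)p$.

The law of $G$ is reversible for the chain in which every edge dies at rate 1 and an edge $e$ is born at rate $p\,w(G+e)/w(G)$. We use the standard Holley–Preston coupling. Generate births on each pair from two independent Poisson clocks, of rates $p_-$ and $p_+-p_-$. Accept all births from the first clock. Accept those from the second with the probability that gives the correct total rate. In stationarity this yields
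$$G_0\subseteq G\subseteq G_0+G_1.$$
Given $\sigma$, the multigraphs $G_0$ and $G_1$ are independent and Poisson, with rates $p_-$ and $p_+-p_-\le7\theta p$ on each bichromatic pair.

Thus $G_0$ is the planted model of degree $d_0=(1-5\theta/k)d=d-O(\theta L)$. For small $\theta$, (B1)–(B3) apply to it. Let $\mathcal L$ denote its lists.

*Step 2: many free vertices are lost.* By Chebyshev's inequality, w.h.p. $G_0$ has $(\bar q(d_0)+o(1))n$ free vertices, and $\bar q(d_0)\ge\bar q(d)$. Call a vertex *lost* if it is free in $G_0$ but not in $G$. If $\sigma$ is regular in $G$, then by (9) the number of lost vertices is at least
$$(\bar q(d)-\alpha-o(1))\,n\ge\big(1-O(L/k)\big)\theta n/k.$$

For each free vertex $v$ of $G_0$, let $j(v)$ be the least colour other than $\sigma(v)$ missing from its neighbourhood. Recolouring $v$ with $j(v)$ stays in $\mathcal C(G_0,\sigma)$, so $j(v)\in\mathcal L(v)$. A lost vertex $v$ has an edge of $G\setminus G_0\subseteq G_1$ to the class $j(v)$.

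Condition on $(G_0,\sigma)$, and consider the edges of $G_1$ from a free vertex $v$ to a vertex $u$ of class $j(v)$. By (B3):

- the expected number with $v$ not simple is at most $\tilde O(n/k^2)\cdot(2n/k)\cdot7\theta p=\tilde O(\theta n/k^2)$;
- the expected number with $|\mathcal L(u)|\ge2$ is at most $(2n/k)\cdot(2n/k^2)\cdot7\theta p=\tilde O(\theta n/k^2)$.

Both counts are Poisson, so they are $\tilde O(\theta n/k^2)$ w.h.p. Hence, outside an event of probability $o(1)$, regularity implies that there is a set $\mathcal U$ of at least $(1-\tilde O(1/k))\theta n/k$ simple vertices with the following property. Each $v\in\mathcal U$ is adjacent in $G$ to a vertex with list $\{j(v)\}$.

*Step 3: each vertex of $\mathcal U$ costs a factor of two.* Every $\tau\in\mathcal C(G,\sigma)$ lies in $\mathcal C(G_0,\sigma)$, so it respects the lists. It therefore agrees with $\sigma$ on $\mathcal U$. Switching any subset of $\mathcal U$ to the colours $j(v)$ gives a member of $\mathcal C(G_0,\sigma)$, because these vertices are simple. Different choices of $\tau$ and of the subset give different colourings. Hence
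$$|\mathcal C(G,\sigma)|\le2^{-|\mathcal U|}\,|\mathcal C(G_0,\sigma)|.$$
By (B1) and (B2), w.h.p. $\frac1n\ln|\mathcal C(G_0,\sigma)|\le\mathcal B(d)+\tilde O(\theta/k^2)$. So $\sigma$ is good. ∎

### 7.4 The lower bound on $Z$

In the planted model, the number of edges is Poisson with mean within $C_k$ of $dn/2$. So every $m$ with $|m-dn/2|\le\sqrt n$ has probability at least $1/(C_k\sqrt n)$, uniformly in $\sigma$. By Lemma 10 we can choose $m=m_n$ in this range such that the average over balanced $\sigma$ of
$$\mathbb E_{\sigma,m}[w(\sigma);\ \sigma\text{ regular but not good}]$$
is $o(1)$. Let $Y$ be the total weight of the good colourings of $G_{n,m}$. By (16), $\mathcal Z/C_k\le\mathbb EY\le C_k\mathcal Z$.

If $(\sigma,\tau)$ is a near pair of proper colourings, then some colour permutation of $\tau$ belongs to $\mathcal C(G,\sigma)$. Near pairs therefore contribute at most
$$\mathbb EY\cdot k!\,e^{(\mathcal B_\theta+\kappa)n+o(n)}$$
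to $\mathbb EY^2$. So Proposition 8 applies whenever $\mathcal B_\theta+\kappa<\varphi(d)$.

Choose
$$\theta=(1+2k^{-2/3})\frac{\delta}{2\ln2}.$$
By (22), $\varphi(d)-\mathcal B_\theta\ge k^{-5/3}\delta/4$. By (11), for small $\delta$,
$$\kappa\le\big(1+O(k^{-2/3})\big)\frac{\delta^2}{8k\ln^22}.$$
Hence $\mathcal B_\theta+\kappa<\varphi(d)$ for all sufficiently small $\delta$.

Proposition 8 now gives $\frac1n\ln Z\ge\varphi(d)-\kappa-\eta$ w.h.p. at every degree below $d$, for every $\eta>0$. Apply this with $\delta+\delta^3$ in place of $\delta$ and with $\eta=\delta^3$. This yields the second inequality of Theorem 2. ∎
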